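\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ppo}{\mathcal{P}^+_1}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\oO}{\overline{\Omega}}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Power concavity of the first eigenfunction]{Power concavity of the first Dirichlet eigenfunction in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every bounded convex domain, a positive power of the first Dirichlet eigenfunction of the Laplacian is concave. If $d$ is the diameter and $\lambda$ the eigenvalue, the exponent $1/(9d\sqrt\lambda)$ works, and up to the factor $9$ it is best possible in every dimension $N\geq2$. A Li--Yau inequality for the heat equation with Dirichlet condition follows.
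\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\Omega\subset\R^N$ be a bounded convex domain of diameter $d$, and let $\lambda$ and $u>0$ be its first Dirichlet eigenvalue and eigenfunction:
$$
\left\{\begin{array}{rl}
\Delta u+\lambda u=0 & \text{in }\Omega\\
u=0 & \text{on }\partial\Omega.
\end{array}\right.
$$
By a classical theorem of Brascamp and Lieb \cite{BL}, $\log u$ is concave. The torsion function of $\Omega$ does better, since its square root is concave \cite{ML,K}. One is led to ask whether some root of $u$ is concave as well, that is, whether the \emph{concavity exponent}
$$
\alpha(\Omega)=\sup\big(\{\alpha>0\,:\,u^\alpha\text{ is concave in }\Omega\}\cup\{0\}\big)
$$
is positive. Lindqvist \cite{L} asked which domain has the largest exponent, see also \cite{HNST}. Our concern is how small the exponent can be. No positive number serves for all convex domains, because $u$ vanishes to high order at a sharp corner.

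Here is the main result (Theorem \ref{main}).
\begin{quote}
``\emph{In {\bf every} bounded convex domain the function $u^\alpha$ is concave for $\alpha=\dfrac{1}{9d\sqrt\lambda}$.}''
\end{quote}
No regularity of the boundary is required, and the constant does not depend on the dimension. The quantity $d\sqrt\lambda$ is the right one (Theorem \ref{optimal}):
\begin{quote}
``\emph{In each dimension $N\geq2$, the statement above becomes false if $9$ is replaced by a number smaller than $1$.}''
\end{quote}
We do not determine the best constant between $1$ and $9$.

To our knowledge, even the inequality $\alpha(\Omega)>0$ was not known for general convex domains. If $\Omega$ is smooth and uniformly convex it follows by compactness, without any estimate, from the strict log-concavity of $u$ and its behavior at the boundary; see \cite{LV} for this circle of ideas. For general convex domains, the Brascamp--Lieb theorem has been improved in two ways. In their proof of the fundamental gap conjecture, Andrews and Clutterbuck \cite{AC} found a sharp modulus of concavity for $\log u$, which gives
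\begin{equation}\label{AC}
D^2\log u\leq-\frac{\pi^2}{d^2}\,\mathrm{Id}.
\end{equation}
More recently Crasta and Fragal\`a \cite{CF}, answering a question of Ishige, Salani and Takatsu, proved that $(-\log(\kappa u))^{1/2}$ is convex if $\max u=1$ and $\kappa$ is below a threshold depending on $d$ and $\lambda$. This notion of concavity comes from \cite{IST}, and Qin, Sun and Wang \cite{QSW} obtained further results of the same kind. Properties of this type do not imply power concavity: the function $e^{-1/x}$ on $(0,1)$ has all of them, and none of its positive powers is concave. In the other direction, Theorem \ref{main} implies the convexity of $(-\log(\kappa u))^{\beta}$ for every $\beta\in(0,1)$, with an explicit $\kappa$ (Corollary \ref{cor}).

\medskip
A model case is given by a construction of Birindelli, Galise and Ishii \cite{BGI} for the truncated Laplacian $\Ppo(D^2v)$, the largest eigenvalue of the Hessian. They found that, in a cube, a principal eigenfunction of $\Ppo$ is the $N$-th root of a product of cosines. In other words, a suitable root of the eigenfunction of $\Delta$ solves $\Ppo(D^2v)+\mu_1^+v=0$, and so it is concave. Their proof uses the product structure to write the quadratic form of the Hessian as a sum of squares.

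In a general domain we use the Dirichlet heat kernel $G(t,x,y)$, which approaches the product $e^{-\lambda t}u(x)u(y)$ for large $t$. We evaluate the Hessian of $\log G$ on a well chosen vector and complete the squares. The error made by replacing $G$ with the product is then paid for by the dissipation of entropy along the heat flow. An initial time interval of length $a$ costs about $\lambda a$, the remaining times cost about $d^2/a$, and the balance gives $d\sqrt\lambda$.

Three known tools enter the argument. The first is Borell's concavity theorem for the heat kernel \cite{B}. The second is the $L^2$ proof of Pr\'ekopa's theorem, as in \cite{BBN,CK}. The third is the calculus of entropy and Fisher information of Bakry--\'Emery \cite{BE} and Otto--Villani \cite{OV}, together with the evolution variational inequality of \cite{AGS}. The new step is their combination in the differential inequality \eqref{key}.

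\medskip
Power concavity has a consequence that log-concavity does not have: the measure $u^2\dd x$ behaves like a nonnegatively curved space of \emph{finite} dimension $N+18d\sqrt\lambda$. This gives a Li--Yau inequality for the heat equation with Dirichlet condition, valid up to the boundary. Parabolic boundary Harnack inequalities and intrinsic ultracontractivity are known in much larger classes of domains \cite{LS,DS}. What is gained here is the differential inequality, and constants that are explicit.

\medskip
Section \ref{prel} collects the facts about the heat kernel that we need. In Section \ref{roots} we recall the case of the cube, prove the main theorem and show that the exponent has the optimal order. Section \ref{appl} contains the application to the heat equation.

\section{Preliminaries}\label{prel}

For symmetric matrices we write $X[\xi,\eta]=X\xi\cdot\eta$, $X:Y=\operatorname{tr}(XY)$ and $|X|^2=X:X$. Unless otherwise stated $\int_\Omega u^2=1$. We set
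$$
W=-\log u,
$$
which is a convex function by \cite{BL}. Since
\begin{equation}\label{hess}
D^2(u^\alpha)=-\alpha u^\alpha\left(D^2W-\alpha\nabla W\otimes\nabla W\right),
\end{equation}
the function $u^{1/m}$ is concave if and only if
\begin{equation}\label{crit}
(\nabla W(x)\cdot\xi)^2\leq m\,D^2W(x)[\xi,\xi]\qquad\text{for all $x\in\Omega$, $\xi\in\R^N$}.
\end{equation}

Let $G(t,x,y)$ be the Dirichlet heat kernel of $\partial_t-\Delta$ in $\Omega$, and let $S=-\log G$. The symbols $\bD$ and $\bD^2$ denote the gradient and the Hessian in all the variables $(t,x,y)$. The first assertion of the next lemma is Borell's theorem \cite{B}. We recall its short proof to fix the normalization.

\begin{lemma}\label{borell}
The function $(s,x,y)\mapsto s\log\big(s^NG(s^2,x,y)\big)$ is concave in $(0,\infty)\times\Omega\times\Omega$. Consequently, if $\tau\in\R$, $\xi,\eta\in\R^N$ and $Z=(2\tau t,\xi,\eta)$, then at $(t,x,y)$
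\begin{equation}\label{Bor}
\bD^2S[Z,Z]+2\tau\,\bD S\cdot Z+2\tau^2t\,\partial_tS-N\tau^2\geq0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathbb P$ be the law of the Brownian bridge from $0$ to $0$ on $[0,1]$, for the generator $\Delta$. Then
$$
s^NG(s^2,x,y)=(4\pi)^{-N/2}e^{-|x-y|^2/(4s^2)}\,\mathbb P(A_{s,x,y}),
$$
where $A_{s,x,y}$ is the set of paths $b$ with $(1-r)x+ry+s\,b(r)\in\Omega$ for all $r\in[0,1]$. Let $A_0$, $A_1$ be the sets corresponding to $(s_0,x_0,y_0)$ and $(s_1,x_1,y_1)$. By the convexity of $\Omega$, the set corresponding to the midpoint contains $(s_0A_0+s_1A_1)/(s_0+s_1)$. Since Gaussian measures are log-concave, $s\log\mathbb P(A_{s,x,y})$ is concave. So is $-|x-y|^2/(4s)$, and the first assertion follows. In particular
$$
\varepsilon\mapsto(1+\varepsilon\tau)\Big(S\big(t(1+\varepsilon\tau)^2,x+\varepsilon\xi,y+\varepsilon\eta\big)-N\log(1+\varepsilon\tau)\Big)
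$$
is convex near $0$. Its second derivative at $0$ is the left hand side of \eqref{Bor}.
\end{proof}

\emph{In the rest of this section $\partial\Omega$ is of class $C^\infty$.} Then $u\in C^\infty(\oO)$, and $\nabla u\neq0$ on $\partial\Omega$. Hence any function in $C^\infty(\oO)$ that vanishes on $\partial\Omega$ is the product of $u$ and a function in $C^\infty(\oO)$. Define $f$ and $\ell$ by
\begin{equation}\label{factor}
G(t,x,y)=e^{-\lambda t}u(x)u(y)f(t,x,y),\qquad \ell=\log f.
\end{equation}
By parabolic regularity and Hopf's lemma, $f$ is smooth and positive in $(0,\infty)\times\Omega\times\oO$. By the eigenfunction expansion, $f-1$ and its derivatives tend to $0$ as $t\to\infty$, uniformly in $y\in\oO$ for each $x$. The operators $\nabla$, $D^2$, $\Delta$ act on the variable $y$ of these functions. We have
$$
\partial_tf=Lf,\qquad\text{where}\quad L=\Delta-2\nabla W\cdot\nabla .
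$$
For each $(t,x)$ the function $\mu(y)=f(t,x,y)u(y)^2$ is a probability density on $\Omega$, and we write $\E[\psi]=\int_\Omega\psi\mu\dd y$. Let
\begin{align*}
\cL\phi&=\mu^{-1}\dv(\mu\nabla\phi)=L\phi+\nabla\ell\cdot\nabla\phi,\\
B(\phi,\psi)&=\E\big[D^2\phi:D^2\psi+2D^2W[\nabla\phi,\nabla\psi]\big].
\end{align*}
Note that $\mu\nabla W$ and $\mu D^2W$ are bounded. So $B$ is a well defined, symmetric and nonnegative form on $C^\infty(\oO)$. Note also that
\begin{equation}\label{ell}
\partial_t\ell=\cL\ell .
\end{equation}

\begin{lemma}\label{calculus}
Fix $t>0$ and $x\in\Omega$. For all $\phi,\psi\in C^\infty(\oO)$,
\begin{align}
\E[\psi\,\cL\phi]&=-\E[\nabla\psi\cdot\nabla\phi],\label{parts}\\
\E[\cL\phi\,\cL\psi]&=B(\phi,\psi)-\E\big[D^2\ell[\nabla\phi,\nabla\psi]\big].\label{bochner}
\end{align}
Moreover, if $\zeta\in C^\infty(\oO)$ and $\E[\zeta]=0$, there exists $\phi\in C^\infty(\oO)$ with $\cL\phi=\zeta$.
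\end{lemma}

\begin{proof}
Both $\mu$ and $\nabla\mu$ vanish on $\partial\Omega$. This gives \eqref{parts}. It also shows that the field $\mu(\cL\phi\,\nabla\psi-D^2\phi\,\nabla\psi)$, which is smooth in $\oO$, vanishes on $\partial\Omega$. Its divergence is
$$
\mu\Big(\cL\phi\,\cL\psi-D^2\phi:D^2\psi-(2D^2W-D^2\ell)[\nabla\phi,\nabla\psi]\Big),
$$
and \eqref{bochner} follows.

Let $\chi=\sqrt\mu=u\sqrt f$. The function
$$
q=\frac{\Delta\chi}{\chi}=-\lambda+\frac{L\sqrt f}{\sqrt f}=-\lambda+\frac{\partial_tf}{2f}-\frac{|\nabla f|^2}{4f^2}
$$
belongs to $C^\infty(\oO)$. Being positive, $\chi$ spans the kernel of $\Delta-q$ with Dirichlet condition. Since $\int_\Omega\chi^2\zeta=0$, the Fredholm alternative gives $z\in C^\infty(\oO)$ with $(\Delta-q)z=\chi\zeta$ and $z=0$ on $\partial\Omega$. Then $\phi=z/\chi$ is smooth in $\oO$, and $\chi\cL\phi=(\Delta-q)(\chi\phi)=\chi\zeta$.
\end{proof}

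The relative entropy and the relative Fisher information of $\mu$ with respect to $u^2$ are
$$
K(t,x)=\E[\ell],\qquad I(t,x)=\E\big[|\nabla\ell|^2\big].
$$
They are smooth in $(t,x)$, and $K$, $\nabla_xK$, $I$ tend to $0$ as $t\to\infty$. Given constants $\sigma\in\R$ and $\xi\in\R^N$, let $\partial=\sigma\partial_t+\xi\cdot\nabla_x$. Differentiating $\int\mu=1$ once and twice we get
\begin{equation}\label{mass}
\E[\partial\ell]=0,\qquad\E[\partial^2\ell]=-\E[(\partial\ell)^2].
\end{equation}
By Lemma \ref{calculus}, for each $(t,x)$ the equation $\cL\phi=-\partial\ell$ has a solution in $C^\infty(\oO)$.

\begin{lemma}\label{derivatives}
Let $\phi\in C^\infty(\oO)$ satisfy $\cL\phi=-\partial\ell$ at a given $(t,x)$, and let $Z(y)=(\sigma,\xi,\nabla\phi(y))$. Then
$$
\partial K=\E[\nabla\ell\cdot\nabla\phi],\qquad\partial I=2B(\ell,\phi),\qquad\E\big[\bD^2\ell[Z,Z]\big]=B(\phi,\phi).
$$
In particular $\partial_tK=-I$ and $\partial_tI=-2B(\ell,\ell)\leq0$.
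\end{lemma}

\begin{proof}
We have $\partial\mu=\mu\,\partial\ell$, and by \eqref{parts}
\begin{equation}\label{transport}
\E[\psi\,\partial\ell]=\E[\nabla\psi\cdot\nabla\phi]\qquad\text{for all }\psi\in C^\infty(\oO).
\end{equation}
Since $\partial K=\E[\ell\,\partial\ell]+\E[\partial\ell]$, the first formula follows. Next, by \eqref{transport} and \eqref{parts},
$$
\partial I=\E\big[|\nabla\ell|^2\partial\ell\big]+2\E[\nabla\ell\cdot\nabla\partial\ell]
=2\E\big[D^2\ell[\nabla\ell,\nabla\phi]\big]+2\E[\cL\ell\,\cL\phi],
$$
and this is $2B(\ell,\phi)$ by \eqref{bochner}. Finally, by \eqref{mass} and by \eqref{transport} with $\psi=\partial\ell$,
\begin{align*}
\E\big[\bD^2\ell[Z,Z]\big]&=\E\big[\partial^2\ell+2\nabla\partial\ell\cdot\nabla\phi+D^2\ell[\nabla\phi,\nabla\phi]\big]\\
&=\E\big[(\cL\phi)^2+D^2\ell[\nabla\phi,\nabla\phi]\big]=B(\phi,\phi).
\end{align*}
For $\partial=\partial_t$ we can take $\phi=-\ell$, by \eqref{ell}.
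\end{proof}

The diameter enters only through the next lemma. It is the integrated form of the evolution variational inequality for the entropy \cite{AGS}, and the proof follows \cite{OV,C}.

\begin{lemma}\label{dissipation}
For every $x\in\Omega$, \ $\displaystyle\int_0^\infty t^2\,|\partial_tI(t,x)|\dd t\leq d^2$.
\end{lemma}

\begin{proof}
Fix $x$ and write $\mu_t$ for $\mu$. Since $K$ and $I$ vanish at infinity, Lemma \ref{derivatives} and Tonelli's theorem give
$$
\int_0^\infty t^2|\partial_tI|\dd t=2\int_0^\infty tI\dd t=2\int_0^\infty K\dd t .
$$
Let $\omega(t)\in[0,d^2/2]$ be half the squared quadratic Wasserstein distance between $\mu_t$ and $u^2$. It suffices to show that $\omega$ is locally Lipschitz and that $\omega'\leq-K$ almost everywhere.

Fix $t$. By the theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{V}, the optimal map from $\mu_t$ to $u^2$ is $T=\nabla\Phi$, with $\Phi$ convex and Lipschitz on $\R^N$, and
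$$
\mu_t(y)=u(T(y))^2\det D^2\Phi(y)\qquad\text{for a.e. }y\in\Omega .
$$
Here $D^2\Phi$ is the Hessian in the sense of Alexandrov. By the convexity of $W$, almost everywhere
$$
\ell=2W(y)-2W(T)+\log\det D^2\Phi\leq2\nabla W\cdot(y-T)+\operatorname{tr}D^2\Phi-N .
$$
The function $\operatorname{tr}D^2\Phi$ is at most the distributional Laplacian of $\Phi$. The density $\mu_t$, extended by $0$, is in $C^1_c(\R^N)$. Integrating by parts, we find
\begin{equation}\label{HWI}
K\leq\int_\Omega(y-T)\cdot(2\mu_t\nabla W+\nabla\mu_t)\dd y=\E[(y-T)\cdot\nabla\ell].
\end{equation}
Let $\Psi=|y|^2/2-\Phi$. Kantorovich duality gives
$$
\omega(s)\geq\omega(t)+\int_\Omega\Psi\,(\mu_s-\mu_t)\dd y\qquad\text{for all }s>0 .
$$
Since $|\nabla\Psi|=|y-T|\leq d$ a.e. in $\Omega$, exchanging $s$ and $t$ we get $|\omega(s)-\omega(t)|\leq d^2\|\mu_s-\mu_t\|_{L^1}$. So $\omega$ is locally Lipschitz. If it is differentiable at $t$, the same inequality and $\partial_t\mu_t=\dv(\mu_t\nabla\ell)$ give
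$$
\omega'(t)=\int_\Omega\Psi\,\partial_t\mu_t\dd y=-\E[(y-T)\cdot\nabla\ell],
$$
which is at most $-K$ by \eqref{HWI}.
\end{proof}

\section{Concave roots of the eigenfunction}\label{roots}

\subsection{Cube}\label{cube}
We first rewrite the computation of \cite{BGI} in our notation. In $Q=(-\frac\pi2,\frac\pi2)^N$ the eigenfunction is a multiple of $\prod_i\cos x_i$, and
\begin{equation}\label{squares}
D^2W[\xi,\xi]-\frac1N(\nabla W\cdot\xi)^2=|\xi|^2+\frac1N\sum_{i<j}(\xi_i\tan x_i-\xi_j\tan x_j)^2 .
\end{equation}
By \eqref{hess}, $v=u^{1/N}$ is concave. The last sum vanishes for a suitable $\xi\neq0$, so $\Ppo(D^2v)+v/N=0$.

To see that no larger power is concave, observe that in any bounded convex domain the concavity of $u^\alpha$ implies
\begin{equation}\label{vanish}
u(z+s(y-z))\geq s^{1/\alpha}u(y)\qquad\text{for }z\in\oO,\ y\in\Omega,\ 0<s\leq1 .
\end{equation}
At a vertex of $Q$ the function $u$ vanishes to order $N$. Since $\lambda=N$ and $d=\pi\sqrt N$, we conclude that
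$$
\alpha(Q)=\frac1N=\frac{\pi}{d\sqrt\lambda}.
$$

\subsection{Convex domains}\label{convex}
We now treat a general domain, using the factorization \eqref{factor}. Assume at first that $\Omega$ is smooth. Fix $x\in\Omega$ and $\xi\in\R^N$, and set
$$
g=\nabla W(x)\cdot\xi,\qquad h=D^2W(x)[\xi,\xi],\qquad k(t)=\xi\cdot\nabla_xK(t,x).
$$
We write $I(t)$ for $I(t,x)$, and a prime for the derivative in $t$. Our aim is to prove that $g^2\leq9d\sqrt\lambda\,h$.

Fix $t>0$ and $\tau\in\R$. Let $\phi_0\in C^\infty(\oO)$ solve $\cL\phi_0=-\xi\cdot\nabla_x\ell$, and let
$$
\phi=\phi_0-2\tau t\,\ell,\qquad\partial=2\tau t\,\partial_t+\xi\cdot\nabla_x,\qquad Z(y)=(2\tau t,\xi,\nabla\phi(y)).
$$
By \eqref{ell} we have $\cL\phi=-\partial\ell$, so Lemma \ref{derivatives} applies with the constant $\sigma=2\tau t$. We evaluate \eqref{Bor} on $Z(y)$ and integrate against $\mu$. By \eqref{factor},
$$
S=W(x)+W(y)+\lambda t-\ell .
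$$
The three terms of \eqref{Bor} that contain $S$ are computed as follows. First, by Lemma \ref{derivatives},
\begin{equation}\label{t1}
\begin{split}
\E\big[\bD^2S[Z,Z]\big]&=h+\E\big[D^2W[\nabla\phi,\nabla\phi]\big]-B(\phi,\phi)\\
&=h-\tfrac12B(\phi,\phi)-\tfrac12\E\big[|D^2\phi|^2\big].
\end{split}
\end{equation}
Second, $\E[\cL\phi]=0$ and $\E[\nabla\ell\cdot\nabla\phi]=\partial K$ give $2\E[\nabla W\cdot\nabla\phi]=\E[\Delta\phi]+\partial K$. Hence, using \eqref{mass},
\begin{equation}\label{t2}
\begin{split}
\E[\bD S\cdot Z]&=g+\E[\nabla W\cdot\nabla\phi]+2\tau t\lambda-\E[\partial\ell+\nabla\ell\cdot\nabla\phi]\\
&=g+2\tau t\lambda+\tfrac12\E[\Delta\phi]-\tfrac12\partial K .
\end{split}
\end{equation}
Third, again by \eqref{mass}, $\E[\partial_tS]=\lambda$. We insert these three formulas in \eqref{Bor} and complete the square:
\begin{equation}\label{square2}
h+2\tau g+6\lambda t\tau^2\geq\tfrac12B(\phi,\phi)+\tau\,\partial K+\tfrac12\E\big[|D^2\phi-\tau\,\mathrm{Id}|^2\big]+\tfrac N2\tau^2 .
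\end{equation}
The last two terms are nonnegative and we discard them. This is why the dimension does not appear in the result.

By Lemma \ref{derivatives},
\begin{equation}\label{kI}
k'=-\xi\cdot\nabla_xI=-2B(\ell,\phi_0),\qquad I'=-2B(\ell,\ell),\qquad\partial K=k-2\tau tI .
\end{equation}
Therefore $\frac12B(\phi,\phi)=\frac12B(\phi_0,\phi_0)+\tau tk'-\tau^2t^2I'$, and \eqref{square2} yields
\begin{equation}\label{key}
\tfrac12B(\phi_0,\phi_0)+\tau\,(tk)'-\tau^2\,(t^2I)'\leq h+2\tau g+6\lambda t\tau^2
\end{equation}
for all $t>0$ and $\tau\in\R$. We use this inequality twice.

For large times we take $\tau=0$, which gives $B(\phi_0,\phi_0)\leq2h$. By \eqref{kI} and the Cauchy--Schwarz inequality for $B$,
$$
|k'|\leq2\sqrt{B(\ell,\ell)\,B(\phi_0,\phi_0)}\leq2\sqrt{h\,|I'|}.
$$
Recall that $k$ and $I$ vanish at infinity. By Lemma \ref{dissipation}, for every $a>0$,
\begin{equation}\label{large}
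|k(a)|\leq2\sqrt h\left(\int_a^\infty\frac{\mathrm{d}t}{t^2}\right)^{1/2}\left(\int_a^\infty t^2|I'|\dd t\right)^{1/2}\leq2d\sqrt{\frac ha}
\end{equation}
and
\begin{equation}\label{large2}
a^2I(a)=a^2\int_a^\infty|I'|\dd t\leq d^2 .
\end{equation}

For small times we drop the first term of \eqref{key}, which is nonnegative, and integrate over $(\varepsilon,a)$. The boundary term $\tau^2\varepsilon^2I(\varepsilon)$ on the left is nonnegative, and $\varepsilon k(\varepsilon)\to0$ by \eqref{large}. Letting $\varepsilon\to0$, dividing by $a$ and using \eqref{large2}, we obtain
$$
h+\tau\,(2g-k(a))+\tau^2\left(3\lambda a+\frac{d^2}{a}\right)\geq0\qquad\text{for all }\tau\in\R .
$$
The discriminant of this polynomial in $\tau$ is nonpositive. Together with \eqref{large}, this gives
$$
|g|\leq\sqrt h\left(\sqrt{3\lambda a+\frac{d^2}{a}}+\frac{d}{\sqrt a}\right).
$$
For $a=d/\sqrt\lambda$ the bracket equals $3(d\sqrt\lambda)^{1/2}$. Thus \eqref{crit} holds with $m=9d\sqrt\lambda$ when $\Omega$ is smooth.

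Let now $\Omega$ be any bounded convex domain, and assume that $0\in\Omega$. For $j\geq2$ choose smooth, uniformly convex domains $\Omega_j$ with
\begin{equation}\label{approx}
\left(1-\tfrac1j\right)\Omega\subset\Omega_j\subset\left(1-\tfrac1{j+1}\right)\Omega .
\end{equation}
Their diameters are at most $d$, and their eigenvalues tend to $\lambda$ by monotonicity and scaling. Their normalized eigenfunctions $u_j$, extended by $0$, form a minimizing sequence for the Rayleigh quotient of $\Omega$. Hence $u_j\to u$ in $L^2(\Omega)$, and in $C^\infty_{\rm loc}(\Omega)$ by interior estimates. So \eqref{crit} passes to the limit. This proves our main result.

\begin{theorem}[\textbf{Power concavity}]\label{main}
Let $\Omega\subset\R^N$ be a bounded convex domain with diameter $d$, first Dirichlet eigenvalue $\lambda$ and first eigenfunction $u>0$. Then $u^{1/(9d\sqrt\lambda)}$ is concave in $\Omega$. In particular
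$$
\alpha(\Omega)\geq\frac{1}{9d\sqrt\lambda}.
$$
\end{theorem}

Let $j_\nu$ be the first positive zero of the Bessel function $J_\nu$. If $r$ is the inradius of $\Omega$, then $\sqrt\lambda\leq j_{N/2-1}/r$. We thus have the purely geometric bound
$$
\alpha(\Omega)\geq\frac{r}{9\,j_{N/2-1}\,d},
$$
which in the plane gives $\alpha(\Omega)\geq r/(22d)$. Moreover, the principal eigenvalue of $\Ppo$ satisfies $\mu_1^+\leq\pi^2/d^2$ in convex domains \cite{PRS}. Hence
$$
\alpha(\Omega)\geq\frac1{9\pi}\sqrt{\frac{\mu_1^+}{\lambda}},
$$
to be compared with the identity $\alpha(Q)=\sqrt{\mu_1^+/\lambda}$ for the cube.

The first part of the next corollary says that, as in the cube, a root of $u$ is a positive supersolution of an eigenvalue problem for $\Ppo$. For $\beta=1/2$, the second part is the concavity property of \cite{CF}, with our own threshold.

\begin{corollary}\label{cor}
Let $\Omega$ be bounded and convex, and let $m=9d\sqrt\lambda$.
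\begin{itemize}
\item[(i)] The function $v=u^{1/(2m)}$ satisfies $\Ppo(D^2v)+\dfrac{\pi^2}{4md^2}\,v\leq0$ in $\Omega$.
\item[(ii)] Normalize $\max u=1$. If $\beta\in(0,1)$ and $0<\kappa\leq e^{-(1-\beta)m}$, then $(-\log(\kappa u))^\beta$ is convex in $\Omega$.
\end{itemize}
\end{corollary}

\begin{proof}
By \eqref{hess} and \eqref{crit}, $D^2v\leq-\frac{v}{4m}D^2W$. Then (i) follows from \eqref{AC}, which extends to nonsmooth domains through \eqref{approx}. For (ii), let $c=-\log\kappa$. The Hessian of $(W+c)^\beta$ is a positive multiple of $(W+c)D^2W-(1-\beta)\nabla W\otimes\nabla W$. This is nonnegative by \eqref{crit}, because $W+c\geq(1-\beta)m$.
\end{proof}

\subsection{On the size of the exponent}\label{size}
The cube shows that Theorem \ref{main} is sharp up to the factor $9\pi$ when $d\sqrt\lambda=\pi N$. The same is true, in any fixed dimension, for all large values of $d\sqrt\lambda$.

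\begin{theorem}\label{optimal}
Let $N\geq2$. For every $s\geq\pi(N+1)$ there is a bounded convex domain $\Omega_s\subset\R^N$ with $d\sqrt\lambda=s$ and
$$
\frac1{9s}\leq\alpha(\Omega_s)\leq\frac\pi s .
$$
Moreover $\limsup_{s\to\infty}s\,\alpha(\Omega_s)\leq1$.
\end{theorem}

\begin{proof}
For $\gamma\geq3$ consider, in polar coordinates, the planar sector
$$
C_\gamma=\{0<\rho<\sqrt{j_\gamma},\ 0<\theta<\pi/\gamma\},
$$
and let $\Omega=C_\gamma\times(0,\sqrt\pi)^{N-2}$. The first eigenfunction of $\Omega$ is a multiple of
$$
J_\gamma(\sqrt{j_\gamma}\,\rho)\sin(\gamma\theta)\prod_{i=3}^N\sin(\sqrt\pi\,x_i),
$$
and $\lambda=d^2=j_\gamma+(N-2)\pi$. So $s=d\sqrt\lambda=j_\gamma+(N-2)\pi$. The eigenfunction vanishes to order $\gamma+N-2$ at the origin, and \eqref{vanish} gives
$$
s\,\alpha(\Omega)\leq\frac{j_\gamma+(N-2)\pi}{\gamma+N-2}.
$$
Let $b=\sin\frac{\pi}{2\gamma}\geq\frac3{2\gamma}$. The sector of radius $1$ and opening $\pi/\gamma$ has eigenvalue $j_\gamma^2$ and contains a disc of radius $b/(1+b)$. Hence $j_\gamma\leq j_0(1+2\gamma/3)<\pi\gamma$, and $s\,\alpha(\Omega)\leq\pi$. Finally, $j_\gamma$ is continuous in $\gamma$, $j_3<3\pi$, and $j_\gamma/\gamma\to1$ as $\gamma\to\infty$. So every $s\geq\pi(N+1)$ is attained, and the last assertion follows. The lower bound is Theorem \ref{main}.
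\end{proof}

\section{Application: Harnack inequalities in convex domains}\label{appl}

Let $\Omega$ be a bounded convex domain, and set
$$
m=9d\sqrt\lambda,\qquad M=N+2m .
$$
By \eqref{vanish} and a change of variables, for $z\in\oO$ and $0<r<R$,
$$
\int_{\Omega\cap B_R(z)}u^2\leq\left(\frac Rr\right)^M\int_{\Omega\cap B_r(z)}u^2 .
$$
At the vertex of the domains of Theorem \ref{optimal}, no exponent smaller than $N+2d\sqrt\lambda/\pi$ is possible in this inequality. Moreover, by \eqref{crit} and the Cauchy--Schwarz inequality, every smooth function $\psi$ satisfies
\begin{equation}\label{CD}
|D^2\psi|^2+2D^2W[\nabla\psi,\nabla\psi]\geq\frac{(\Delta\psi)^2}{N}+\frac{(2\nabla W\cdot\nabla\psi)^2}{2m}\geq\frac{(L\psi)^2}{M}.
\end{equation}
This is the curvature-dimension condition $CD(0,M)$ of \cite{BE} for $L$. It allows us to apply the method of Li and Yau \cite{LY} to the Dirichlet problem.

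\begin{theorem}[\textbf{Li--Yau}]\label{LiYau}
Let $w$ solve $\partial_tw=\Delta w$ in $(0,\infty)\times\Omega$, with zero Dirichlet condition and with a nonnegative, nonzero initial datum in $L^2(\Omega)$. Then $F=e^{\lambda t}w/u$ satisfies
\begin{equation}\label{LY}
|\nabla\log F|^2-\partial_t\log F\leq\frac{M}{2t}\qquad\text{in }(0,\infty)\times\Omega .
\end{equation}
Consequently, for $0<t<s$ and $y,z\in\Omega$,
\begin{equation}\label{harnack}
F(t,y)\leq F(s,z)\left(\frac st\right)^{M/2}\exp\left(\frac{|y-z|^2}{4(s-t)}\right),
\end{equation}
and the heat kernel satisfies, for all $t>0$ and $x,y\in\Omega$,
\begin{equation}\label{IU}
G(t,x,y)\leq\left(e+\frac{e\,d^2}{2Mt}\right)^{M/2}e^{-\lambda t}u(x)u(y).
\end{equation}
\end{theorem}

\begin{proof}
Assume first that $\Omega$ is smooth. Then $F$ is smooth and positive in $(0,\infty)\times\oO$, and $\partial_tF=LF$. Let $\psi=\log F$ and
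$$
P=|\nabla\psi|^2-\partial_t\psi=-L\psi .
$$
Bochner's formula and \eqref{CD} give
\begin{align*}
(\partial_t-L)P&=2\nabla\psi\cdot\nabla P-2|D^2\psi|^2-4D^2W[\nabla\psi,\nabla\psi]\\
&\leq2\nabla\psi\cdot\nabla P-\frac2MP^2 .
\end{align*}
Fix $0<t_0<t_1$ and $\varepsilon>0$, and let $Y=(t-t_0)P$. The function $Y$ is bounded in $[t_0,t_1]\times\Omega$, and $W\to+\infty$ at $\partial\Omega$. So $Y-\varepsilon W$ attains its maximum over this set. If it does so at $t=t_0$, then $Y=0$ at that point. Otherwise, at that point $\nabla Y=\varepsilon\nabla W$ and $(\partial_t-L)(Y-\varepsilon W)\geq0$. Since $LW=\lambda-|\nabla W|^2$, we get
\begin{align*}
0&\leq P-\frac2M(t-t_0)P^2+\varepsilon\left(2\nabla\psi\cdot\nabla W+\lambda-|\nabla W|^2\right)\\
&\leq P-\frac2M(t-t_0)P^2+\varepsilon\left(\lambda+|\nabla\psi|^2\right).
\end{align*}
Thus $\frac2MY^2\leq Y+C\varepsilon$ at that point, with $C$ independent of $\varepsilon$. As $W$ is bounded below, letting $\varepsilon\to0$ we find $Y\leq M/2$ in $[t_0,t_1]\times\Omega$. Letting $t_0\to0$ we obtain \eqref{LY}.

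For a general $\Omega$, solve the heat equation in the domains \eqref{approx}, with the restrictions of the initial datum. These solutions increase to $w$, and they converge in $C^\infty_{\rm loc}$ by interior estimates. So \eqref{LY} passes to the limit.

Integrating \eqref{LY} along the segment from $(t,y)$ to $(s,z)$ gives \eqref{harnack}. We apply \eqref{harnack} with the initial datum $G(\varepsilon,x,\cdot)$ and let $\varepsilon\to0$. It follows that \eqref{harnack} holds for $F=f(\cdot,x,\cdot)$, with $f$ defined by \eqref{factor}. Multiplying by $u(z)^2$ and integrating in $z$, we get
$$
f(t,x,y)\leq\left(\frac st\right)^{M/2}\exp\left(\frac{d^2}{4(s-t)}\right).
$$
The choice $s=t+d^2/(2M)$ gives \eqref{IU}.
\end{proof}

\begin{remark}
The Brascamp--Lieb theorem and the estimate \eqref{AC} remain true for $-\Delta+V$ with $V$ convex. Theorem \ref{main} does not, whatever the constant. Indeed, let $\Omega=(-1,1)$ and $V_n(x)=n\max(x,0)^2$, and let $\lambda_n$ and $u_n>0$ be the first eigenvalue and eigenfunction, with $\int u_n^2=1$. Testing with functions supported in $(-1,0)$ we find $\lambda_n\leq\pi^2$. Hence $d\sqrt{\lambda_n}\leq2\pi$ and
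$$
\int_{1/2}^{3/4}u_n^2\leq\frac4n\int_{-1}^1V_nu_n^2\leq\frac{4\pi^2}{n}.
$$
If $u_n^\alpha$ were concave for a fixed $\alpha>0$, we would have
$$
u_n\geq8^{-1/\alpha}\max u_n\geq\frac{8^{-1/\alpha}}{\sqrt2}\qquad\text{in }\left[\tfrac12,\tfrac34\right],
$$
which is impossible for large $n$. What fails for a general convex potential is Lemma \ref{borell} with $\tau\neq0$, that is, the joint concavity in space and in the square root of time.
\end{remark}

\end{document}
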